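\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{question}{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Sphere}{\mathbb{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\ord}{ord}

\title[Umbilics and non-algebraicity]
{Umbilics and the non-algebraicity of the Lawson surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


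\begin{document}

\setlength{\parindent}{0pt}
\setlength{\parskip}{\medskipamount}

\begin{abstract}
We give a short proof of the theorem of L.~Heller and S.~Heller that
the Lawson surfaces $\xi_{k,l}$ with $kl>1$ are not algebraic.
The obstruction turns out to be local: no piece of an algebraic
minimal surface in $\Sphere^3$ has an isolated umbilic. The theorem
therefore holds for all closed minimal surfaces of genus at least two.
The proof rests on a power series recursion and on counting zeros and
poles on a compact Riemann surface.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Great spheres and Clifford tori are minimal surfaces in $\Sphere^3$
with equations of degree one and two. Whether a closed embedded minimal
hypersurface of a sphere can fail to be algebraic was asked by
Hsiang~\cite[Problem~3]{Hsiang} in 1967. Three years later,
Lawson~\cite{Lawson} found closed embedded minimal surfaces
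$\xi_{k,l}\subset\Sphere^3$ of genus $kl$ and proposed $\xi_{2,2}$ as
an example. L.~Heller and S.~Heller~\cite{HH} recently confirmed this
in the following form.

\begin{maintheorem}
Let $k\geq l\geq1$ be integers with $kl>1$. Every polynomial
$P\in\R[X_1,X_2,X_3,X_4]$ that vanishes on $\xi_{k,l}$ is divisible
in this ring by $X_1^2+X_2^2+X_3^2+X_4^2-1$.
\end{maintheorem}

The purpose of this paper is to give a simpler proof. All we need to
know about $\xi_{k,l}$ is that it has an isolated umbilic.

\begin{theorem}\label{thm:umbilic}
A minimally immersed disk in $\Sphere^3$ which has an umbilic and is
not totally geodesic is not algebraic.
\end{theorem}

This also gives a negative answer to the question at the end
of~\cite{HH}, whether some compact embedded minimal surface of higher
genus is algebraic.

\begin{corollary}\label{cor:closed}
No minimal immersion of a closed connected oriented surface of genus
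$g\geq2$ into $\Sphere^3$ is algebraic. The only closed connected
embedded algebraic minimal surfaces in $\Sphere^3$ are the great
spheres and the Clifford tori.
\end{corollary}

Results before~\cite{HH} mostly concerned the degree of a possible
equation. For the Lawson surfaces it was bounded from below by Perdomo
and Mesa~\cite{PerdomoMesa}, and the minimal surfaces of degree three
were determined by Perdomo~\cite{Perdomo} and Wang~\cite{Wang}.
The proof in~\cite{HH} studies the position and the normal along a
great circle contained in $\xi_{k,l}$. It continues them analytically
by means of Fuchsian DPW potentials and loop group factorizations,
establishes a reflection principle for the monodromy, passes to a
finite cover through a comparison with an elliptic integral, and
concludes with the theorem of~\cite{Heller} on nonabelian monodromy.
None of these steps is needed here.

We do share three ideas with~\cite{HH}. The first is to restrict
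algebraic data to a curve \cite[Proposition~3.6]{HH}; our curve is a
complex null curve instead of a great circle. The second is to bound
the poles of the Hopf differential by expressing it through logarithmic
differentials \cite[Propositions~3.2 and~4.5]{HH}. The third goes back
to Dorfmeister and Haak~\cite{DorfmeisterHaak}, who showed that an
umbilic makes the isotropy of the dressing action trivial; see also
\cite[Lemma~4.2]{HH}. Our Proposition~\ref{prop:integrals} is an
inhomogeneous version of their computation, in the style of the
recursion of Pinkall and Sterling~\cite{PinkallSterling}.
The associated family~\cite{Hitchin,Bobenko} and its complexification
(see, for example,~\cite{Kobayashi}) are standard, and its restriction
to a null curve is the normalized potential as described by
Wu~\cite{Wu}. Everything we use from these sources is proved below.

\noindent\textbf{Outline of the proof.}
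Let $z$ be a conformal coordinate centered at the umbilic, and treat
$w=\overline z$ as an independent variable. Suppose that the immersion
$f$ is algebraic. The curve $z=0$ is the zero set of the Hopf
differential, so it is algebraic too, and so are all Taylor
coefficients of $f$ along it. The metric and the conjugate Hopf
differential give two meromorphic one-forms $a,b$ on a compact model
$Y$ of this curve. At an umbilic, the Gauss equation expresses every
alternating iterated integral of $a$ and $b$ through the Taylor
coefficients of $f$, without any integration. These integrals are
therefore meromorphic functions on $Y$. Those of even length have a
bounded number of poles but zeros of unbounded order, which is absurd.

\textbf{Organization of the paper.}
Section~\ref{sec:preliminaries} collects the facts about algebraic
functions and the structure equations.
Section~\ref{sec:curve} shows that the Taylor coefficients and the
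iterated integrals are algebraic. In Section~\ref{sec:poles} we count
zeros and poles and deduce the results stated above.

\section{Preliminaries}\label{sec:preliminaries}

This section sets up the notation and derives the one identity,
\eqref{eq:recursion}, that we need from the theory of integrable
systems.

\subsection{Algebraic surfaces and algebraic functions}
\label{sec:algebraicity}

Write $|X|^2=X_1^2+\dots+X_4^2$.

\begin{definition}\label{def:algebraic}
An immersed surface in $\Sphere^3$ is \emph{algebraic} if its image
lies in the zero set of some $P\in\R[X_1,\dots,X_4]$ that is not
divisible by $|X|^2-1$.
\end{definition}

This is equivalent to \cite[Definition~2.1]{HH}, because $|X|^2-1$
generates the ideal of $\Sphere^3$.

Given holomorphic coordinates $t_1,\dots,t_d$ near a point, the
meromorphic germs that are algebraic over $\C(t_1,\dots,t_d)$ form a
field, and this field contains every meromorphic germ algebraic over
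it. Differentiating the minimal equation of such a germ $\phi$ shows
that its partial derivatives lie in $\C(t_1,\dots,t_d,\phi)$.
We denote by $\K$ the field of meromorphic germs at $0\in\C$, in one
variable $w$, that are algebraic over $\C(w)$.
The next lemma is classical.

\begin{lemma}\label{lem:primitive}
Let $L$ be a field with $\C(w)\subset L\subset\K$.
If $\phi\in\K$ and $\phi'\in L$, then $\phi\in L$.
\end{lemma}

\begin{proof}
Let $\phi^n+c\,\phi^{n-1}+\dots=0$ be the minimal equation of $\phi$
over $L$. As $L$ is closed under differentiation, the derivative
$(n\phi'+c')\phi^{n-1}+\dots=0$ is an equation over $L$ of lower
degree. Its coefficients must vanish, so $\phi+c/n$ is constant.
\end{proof}

\subsection{The complexified structure equations}\label{sec:structure}

Let $f$ be a conformal minimal immersion of a disk into $\Sphere^3$,
with unit normal $\nu$. Both maps are real analytic. The Hopf
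differential $p\,\dd z^2=\langle f_{zz},\nu\rangle\,\dd z^2$ is
holomorphic, and its zeros are the umbilics~\cite{Lawson}. Here and
below, $\langle\cdot,\cdot\rangle$ is extended complex bilinearly.
Assume that $f$ is not totally geodesic and has an umbilic at $z=0$.
We choose $z$ so that
\begin{equation}\label{eq:hopf}
 p(z)=z^m,\qquad m\geq1.
\end{equation}
Indeed, if $p=z^m(\sum_j\gamma_jz^j)^2$ with $\gamma_0\ne0$, then
$z\bigl(\sum_j\frac{m+2}{m+2+2j}\gamma_jz^j\bigr)^{2/(m+2)}$ is such a
coordinate.

Replace $\overline z$ by an independent variable $w$ in the Taylor
series of $f$ and $\nu$. This gives holomorphic germs
$f,\nu\colon(\C^2,0)\to\C^4$, for which all analytic identities of the
real surface remain true. In particular,
$\langle f_z,f_z\rangle=\langle f_w,f_w\rangle=0$. Set
\[
 E=\langle f_z,f_w\rangle,\qquad \mu=E_z/E,\qquad
 q=\langle f_{ww},\nu\rangle.
\]
Then $E(0,0)\ne0$, and $q$, being the conjugate of $p$, is a function
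of $w$ alone that is not identically zero. Expanding in the frame
$f,f_z,f_w,\nu$ gives the usual structure equations
\begin{equation}\label{eq:structure}
 f_{zz}=\mu f_z+p\nu,\qquad
 f_{zw}=-Ef,\qquad
 \Bigl(\frac{f_w}{E}\Bigr)_w=\frac qE\,\nu,\qquad
 \nu_w=-\frac qE\,f_z.
\end{equation}
Comparing $(f_{zz})_w$ with $(f_{zw})_z$ yields the Gauss equation
\begin{equation}\label{eq:gauss}
 \mu_w=\frac{pq}{E}-E.
\end{equation}

Rotate $\Sphere^3$ so that the tangent plane at the umbilic is
$\R^2\times\{0\}$, and let $x,y$ be the first two components of $f$.
They are holomorphic coordinates centered at $0\in\C^2$, and
$x_w(0,0)=\overline{x_z(0,0)}\ne0$. We may therefore take $x(0,w)$ as
a new variable in place of $w$, leaving $z$ unchanged, so that
\begin{equation}\label{eq:normalization}
 x(0,w)=w.
\end{equation}
With $E,\mu,q$ defined using the new variable,
equations~\eqref{eq:hopf}--\eqref{eq:gauss} still hold, and we still
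have $E(0,0)\neq0$ and $q=q(w)\not\equiv0$.

\subsection{The associated family}\label{sec:family}

Put
\[
 \sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
 \Lambda=\begin{pmatrix}0&p\\1&0\end{pmatrix},\qquad
 W=\begin{pmatrix}0&E\\q/E&0\end{pmatrix},
\]
and define holomorphic matrices $G_n(z,w)$ on a small bidisk by
\begin{equation}\label{eq:integrals}
 G_0=\mathrm{Id},\qquad
 G_{n+1}(z,w)=\int_0^w W(z,t)\,G_n(z,t)\,\dd t.
\end{equation}
They are diagonal for even $n$ and off-diagonal for odd $n$.
The Picard series $G=\sum_n\lambda^nG_n$ solves $G_w=\lambda WG$ with
$G|_{w=0}=\mathrm{Id}$ for every $\lambda\in\C$. Since $W$ is
trace-free, $\det G=1$.

\begin{lemma}\label{lem:recursion}
Let $\mu_0(z)=\mu(z,0)$. For all $n\geq0$,
\begin{equation}\label{eq:recursion}
 [\Lambda,G_{n+1}]=\mu\,\sigma G_n-\mu_0\,G_n\sigma-2\,\partial_zG_n.
\end{equation}
\end{lemma}

\begin{proof}
For $\lambda\neq0$, let $A=\frac12(\mu\sigma-\lambda^{-1}\Lambda)$ and
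$B=\lambda W$. We have $W_z=\mu\sigma W$, $[\sigma,W]=2\sigma W$ and
$[\Lambda,W]=(pq/E-E)\sigma$. Hence~\eqref{eq:gauss} gives
\[
 A_w-B_z+[A,B]=\tfrac12\bigl(\mu_w-pq/E+E\bigr)\sigma=0,
\]
which is the flatness of the associated family. Let $A_0=A|_{w=0}$ and
$H=G_z-AG+GA_0$. Then $H|_{w=0}=0$ and
\[
 H_w=BG_z+(B_z-A_w-AB)G+BGA_0=BH.
\]
Thus $H=0$, and~\eqref{eq:recursion} is the coefficient of $\lambda^n$
in this identity.
\end{proof}

\section{The null curve through an umbilic}\label{sec:curve}

We now study the expansion of an algebraic immersion along the curve
$z=0$. Let $\cR$ be the ring of holomorphic germs
\[
 \phi(z,w)=\sum_{j\geq0}\phi_j(w)z^j
 \qquad\text{with all }\phi_j\in\K.
\]
It is closed under $\partial_z$ and $\partial_w$, and it contains
every holomorphic germ depending on $z$ alone. Since $\K((z))$ is a
field, a quotient of elements of $\cR$ lies in $\cR$ whenever it is
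holomorphic.

\subsection{Algebraicity of the Taylor coefficients}

\begin{proposition}\label{prop:taylor}
If $f$ is algebraic, then $E,\mu,q$ and the components of $f$ and
$\nu$ belong to $\cR$.
\end{proposition}

\begin{proof}
Let $\cN$ be the ring of holomorphic germs at $0\in\C^2$ that are
algebraic over $\C(x,y)$.

\textbf{The Hopf differential.}
The complex polynomials vanishing on the germ $f$ form a prime ideal.
It contains the irreducible polynomial $|X|^2-1$ and a polynomial not
divisible by it. The components of $f$ therefore generate a field of
transcendence degree at most two. As the coordinates $x,y$ are
algebraically independent, all components of $f$ lie in $\cN$.

Consider the vector field $D=x_z^{-1}\partial_z$. In the coordinates
$(x,y)$ it has the form $\partial_x+\theta\,\partial_y$. The identity
$\langle Df,Df\rangle=0$ is a quadratic equation for $\theta$ over
$\cN$, whose leading coefficient $\langle f_y,f_y\rangle$ equals $1$
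at the origin. So $\theta\in\cN$, and $D$ maps $\cN$ into itself.
By~\eqref{eq:structure}, $D^2f$ is the sum of a multiple of $f_z$ and
of $h\nu$, where
\[
 h=z^m(Dz)^2.
\]
Hence $h^2=\langle D^2f,D^2f\rangle\in\cN$, and so $h\in\cN$.

\textbf{Restriction to $z=0$.}
We claim that $\phi|_{z=0}\in\K$ for every $\phi\in\cN$.
Choose an irreducible polynomial $\sum_jP_j(x,y)T^j\in\C[x,y,T]$ with
root $T=\phi$, and put $\eta(w)=y(0,w)$. By~\eqref{eq:normalization},
\begin{equation}\label{eq:restriction}
 \sum_jP_j\bigl(w,\eta(w)\bigr)\,\bigl(\phi|_{z=0}\bigr)^j=0.
\end{equation}
First take $\phi=h$. Then $P_0\ne0$ because $h\not\equiv0$, while
$h|_{z=0}=0$ because $m\geq1$. Thus $P_0(w,\eta(w))=0$, which shows
that $\eta\in\K$. For general $\phi$, the $P_j$ have no common factor
and hence only finitely many common zeros in $\C^2$. They cannot all
vanish on the curve $(w,\eta(w))$. So~\eqref{eq:restriction} is a
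nontrivial equation over $\K$, and the claim follows.

\textbf{Expansion in $z$.}
The functions $s=x-w$ and $w$ are coordinates in which $D=\partial_s$
and the curve $z=0$ is $s=0$. By Taylor's formula and the claim, every
$\phi\in\cN$ satisfies
\[
 \phi=\sum_{j\geq0}\frac{(D^j\phi)|_{z=0}}{j!}\,s^j\in\K[[s]].
\]
Write $z=\sum_{j\geq1}c_j(w)s^j$, where $c_1(0)\ne0$. In the series
$h=z^m(\partial_sz)^2\in\K[[s]]$, the coefficient of $s^m$ is
$c_1^{m+2}$. For $j\geq2$, the coefficient of $s^{m+j-1}$ is
\[
 (m+2j)\,c_1^{m+1}c_j+
 \text{a polynomial in }c_1,\dots,c_{j-1}
 \text{ with integer coefficients}.
\]
By induction, all $c_j$ lie in $\K$. Inverting the series gives
$s\in z\,\K[[z]]$, and substitution gives $\cN\subset\cR$.
In particular, the components of $f$ lie in $\cR$. The same then
holds, in turn, for $E=\langle f_z,f_w\rangle$, $\mu=E_z/E$,
$\nu=(f_{zz}-\mu f_z)/z^m$ and $q=\langle f_{ww},\nu\rangle$.
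\end{proof}

\subsection{Algebraicity of the iterated integrals}

Integration in $w$ does not preserve $\cR$. At an umbilic, however,
the matrices $G_n$ can be computed from~\eqref{eq:recursion} without
integrating.

\begin{proposition}\label{prop:integrals}
If $\mu\in\cR$, then every $G_n$ has entries in $\cR$.
\end{proposition}

\begin{proof}
Let $n\geq1$, and assume the assertion for $G_0,\dots,G_{n-1}$.
By~\eqref{eq:recursion} with index $n-1$, the commutator
$[\Lambda,G_n]$ has entries in $\cR$.

If $n$ is even, write
$G_n=\left(\begin{smallmatrix}u&0\\0&v\end{smallmatrix}\right)$.
The lower left entry of $[\Lambda,G_n]$ is $u-v$, so $u-v\in\cR$.
The coefficient of $\lambda^n$ in $\det G=1$ expresses $u+v$ as a
polynomial in the entries of $G_1,\dots,G_{n-1}$. Hence $u,v\in\cR$.

If $n$ is odd, write
$G_n=\left(\begin{smallmatrix}0&u\\v&0\end{smallmatrix}\right)$.
Then $[\Lambda,G_n]=r\sigma$ with $r=pv-u$, so $r\in\cR$.
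Multiply~\eqref{eq:recursion} by $\Lambda$ and take the trace. The
left-hand side drops out, leaving
\[
 0=-(\mu+\mu_0)\,r-2(u_z+pv_z).
\]
Substituting $u=pv-r$, we find
\[
 2pv_z+p'v=r_z-\tfrac12(\mu+\mu_0)\,r\in\cR.
\]
For $v=\sum_jv_j(w)z^j$ and $p=z^m$, the left-hand side equals
\[
 \sum_{j\geq0}(m+2j)\,v_j(w)\,z^{m+j-1}.
\]
Since $m\geq1$, no factor $m+2j$ is zero. Thus all $v_j$ lie in $\K$,
and $v$ and $u=pv-r$ lie in $\cR$.
\end{proof}

\section{Zeros and poles}\label{sec:poles}

It remains to show that the iterated integrals cannot all be
algebraic. We first prove a general fact about compact Riemann
surfaces, and then apply it to the curve $z=0$.

\subsection{Iterated integrals on a compact Riemann surface}

\begin{lemma}\label{lem:poles}
Let $a,b$ be nonzero meromorphic one-forms on a compact connected
Riemann surface $Y$, both holomorphic at a point $o$. Assume that the
quadratic differential $ab$ has at most double poles. Then the germs
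at $o$ defined by
\begin{equation}\label{eq:psi}
 \psi_0=1,\qquad
 \psi_{2n+1}=\int_o\psi_{2n}\,b,\qquad
 \psi_{2n+2}=\int_o\psi_{2n+1}\,a
\end{equation}
do not all extend to meromorphic functions on $Y$.
\end{lemma}

\begin{proof}
Suppose that they do. By induction, $\psi_n\not\equiv0$ and
$\ord_o\psi_n\geq n$. At any point of $Y$, a nonconstant meromorphic
function $\psi$ satisfies $\ord\psi\geq\min\{0,1+\ord\dd\psi\}$,
since differentiation raises the order of a pole by one.
Using this twice gives
\[
 \ord\psi_{2n+2}\geq
 \min\bigl\{0,\ 1+\ord a,\ 2+\ord(ab)+\ord\psi_{2n}\bigr\}.
\]
As $2+\ord(ab)\geq0$, induction shows that
$\ord\psi_{2n}\geq\min\{0,1+\ord a\}$ everywhere. Counted with
multiplicity, $\psi_{2n}$ thus has no more poles than $a$, but at
least $2n$ zeros. For large $n$ this is impossible.
\end{proof}

\subsection{Non-algebraicity}

\begin{proof}[Proof of Theorem~\ref{thm:umbilic}]
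Let $f$ be as in Section~\ref{sec:structure}, and suppose that it is
algebraic. Let $\phi_1,\phi_2,\phi_3,\phi_4$ be the first components
of $f$, $f_w/E$, $\nu$, $f_z$, restricted to $z=0$.
By Proposition~\ref{prop:taylor}, these four germs, together with
$E(0,w)$ and $q(w)$, generate a finite extension $L\subset\K$ of
$\C(w)$. Let $Y$ be the compact Riemann surface with function field
$L$. The realization of $L$ by germs at $w=0$ singles out a point
$o\in Y$ at which $w$ is a local coordinate. The one-forms
\[
 a=E(0,w)\,\dd w,\qquad b=\frac{q(w)}{E(0,w)}\,\dd w
\]
are nonzero, meromorphic on $Y$, and holomorphic at $o$.

Along $z=0$, the structure equations~\eqref{eq:structure} give the
cyclic system
\[
 \dd\phi_1=\phi_2\,a,\qquad
 \dd\phi_2=\phi_3\,b,\qquad
 \dd\phi_3=-\phi_4\,b,\qquad
 \dd\phi_4=-\phi_1\,a.
\]
If one $\phi_i$ vanished identically, then all of them would, whereas
$\phi_1=w$ by~\eqref{eq:normalization}. Multiplying the four
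equations therefore gives
\[
 (ab)^2=\frac{\dd\phi_1}{\phi_1}\,\frac{\dd\phi_2}{\phi_2}\,
        \frac{\dd\phi_3}{\phi_3}\,\frac{\dd\phi_4}{\phi_4}.
\]
Each factor on the right has at most simple poles, so $ab$ has at most
double poles.

By~\eqref{eq:integrals}, the germ $\psi_n$ of~\eqref{eq:psi} is the
nonzero entry in the first column of $G_n(0,w)$.
Propositions~\ref{prop:taylor} and~\ref{prop:integrals} show that
$\psi_n\in\K$. If $\psi_n\in L$, then $\psi_{n+1}'\in L$, and so
$\psi_{n+1}\in L$ by Lemma~\ref{lem:primitive}. Hence every $\psi_n$
is a meromorphic function on $Y$, contradicting
Lemma~\ref{lem:poles}.
\end{proof}

\begin{proof}[Proof of the Main Theorem and of
Corollary~\ref{cor:closed}]
Let $f$ be a minimal immersion of a closed connected oriented surface
of genus $g\geq2$. It is not totally geodesic, for it would then be a
covering of a great sphere. Its Hopf differential is thus a nonzero
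holomorphic quadratic differential, with $4g-4>0$ zeros.
By Theorem~\ref{thm:umbilic}, applied near one of them, every real
polynomial vanishing on the image of $f$ is divisible by $|X|^2-1$.
This is the first assertion of the corollary. Since $\xi_{k,l}$ is a
closed embedded minimal surface of genus $kl$~\cite{Lawson}, it
contains the Main Theorem.

A closed embedded surface in $\Sphere^3$ is orientable. If it is
connected, minimal and algebraic, its genus is therefore zero or one.
A minimal sphere is a great sphere by Almgren~\cite{Almgren}, and an
embedded minimal torus is a Clifford torus by Brendle~\cite{Brendle}.
This proves the second assertion of the corollary.
\end{proof}

The hypothesis $m\geq1$ entered twice: it made the null curve $z=0$
algebraic, and it made the operator $2p\,\partial_z+p'$ injective.
It cannot be dropped, as Lawson's ruled tori and Klein
bottles~\cite{Lawson} are algebraic and have no umbilics. Our argument
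does not decide whether there are further examples of this kind.

\begin{question}
Is every algebraic minimal surface in $\Sphere^3$ ruled by arcs of
great circles?
\end{question}

\end{document}
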